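\documentclass[12pt]{article}
\usepackage[cm]{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\ddb}{\sqrt{-1}\partial\overline{\partial}}
\newcommand{\ve}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}

\begin{document}

\begin{center}
{\Large\bf Smooth collapsing of the K\"ahler-Ricci flow\\[3pt] on Hirzebruch surfaces and Fano bundles}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip\noindent
{\bf Abstract} \ We study the K\"ahler-Ricci flow when it collapses the fibers of a Fano bundle in finite time, starting from an arbitrary K\"ahler metric. We show that the limit is always a smooth K\"ahler metric on the base, and that the base with this metric is the Gromov-Hausdorff limit. The convergence is $C^\infty$ on the total space if and only if the fiber is K-semistable. It admits a smooth first order expansion in time if and only if the fiber is K\"ahler-Einstein. This covers the Hirzebruch surfaces and all projective bundles.

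\section{Introduction}

On a compact K\"ahler manifold $X$, the K\"ahler-Ricci flow
\begin{equation}\label{KRF}
\frac{\partial}{\partial t}\omega=-\Ric(\omega),\qquad \omega(0)=\omega_0,
\end{equation}
exists for as long as the class $[\omega_0]-2\pi t\,c_1(X)$ is K\"ahler \cite{Cao,TZ}. If this fails at a finite time $T$, the flow is expected to carry out the contraction defined by the limiting class. It may shrink $X$ to a point, contract a subvariety, or collapse the fibers of a fibration. In the second case the metrics converge smoothly away from the subvariety. In the third case the curvature blows up along every fiber, and the regularity of the limit is much less clear.

Song and Weinkove \cite{SW1} exhibited all three behaviors on the Hirzebruch surfaces $\pi:M_k\to\mathbb P^1$ and their higher-dimensional analogues, as conjectured by Feldman, Ilmanen and Knopf \cite{FIK}. They assumed that $\omega_0$ has Calabi symmetry. In their notation, $M_k$ has two disjoint sections $D_0,D_\infty$, and
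$$\frac1{2\pi}[\omega_0]=\frac{b_0}{k}[D_\infty]-\frac{a_0}{k}[D_0],\qquad 0<a_0<b_0 .$$
The fibers collapse when $k\ge2$, or when $k=1$ and $b_0<3a_0$. In this case they proved Gromov-Hausdorff convergence to a round $\mathbb P^1$, and $C^\beta$ convergence of the metrics away from $D_0\cup D_\infty$. In the other two cases the symmetry is now known to be unnecessary, by Perelman's diameter bound \cite{SeT} and by \cite{SW2}.

Collapsing without symmetry was studied by Song, Sz\'ekelyhidi and Weinkove \cite{SSW} on projective bundles and by Fu and Zhang \cite{FZ} on certain Fano bundles. They obtained Gromov-Hausdorff convergence along subsequences. Following \cite{JST}, Type I curvature bounds were proved for collapsing surfaces \cite{XZ,JS1,CCHZ} and for bundles with K\"ahler-Einstein fiber \cite{JS2}. Jian and Song \cite{JS3,JS4} then established Type I bounds for the scalar curvature and the fiber diameter at every finite time singularity. They deduced that there is a unique Gromov-Hausdorff limit, homeomorphic to the base. For Fano bundles they also showed that the limiting potential on the base is $C^{1,1}$ \cite{JS2}. This gives a bounded limiting metric, and it is the best regularity that we have found in the literature.

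Our first result is that on a Hirzebruch surface both the limit and the convergence are smooth.

\begin{theorem}\label{thm1}
Let $\omega_0$ be any K\"ahler metric on $M_k$, where $k\ge2$, or $k=1$ and $b_0<3a_0$. Let $T=(b_0-a_0)/2k$. There are a smooth K\"ahler metric $\omega_T$ on $\mathbb P^1$ and a smooth $(1,1)$-form $\eta$ on $M_k$, restricting to a round metric on each fiber, such that the solution of (\ref{KRF}) satisfies
$$\frac{\omega(t)-\pi^*\omega_T}{T-t}\longrightarrow\eta\quad\text{in }C^\infty(M_k)\text{ as }t\to T.$$
The Gromov-Hausdorff distance from $(M_k,\omega(t))$ to $(\mathbb P^1,\omega_T)$ is at most $C\sqrt{T-t}$.
\end{theorem}

In particular $\omega(t)-\pi^*\omega_T=O(T-t)$ in every $C^\ell$ norm. This rate is optimal, since the fibers have area proportional to $T-t$. Under Calabi symmetry $\omega_T$ is $U(2)$-invariant, hence round, and we recover the limit of \cite{SW1}.

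We now turn to arbitrary dimensions and arbitrary fibers. Let $X$ have dimension $n$, and let $\pi:X\to Y$ be a surjective holomorphic map with connected fibers. Here $Y$ is a subvariety of a compact K\"ahler manifold, of dimension $m$ with $0<m<n$. We assume that
\begin{equation}\label{class}
[\omega_0]-2\pi T c_1(X)=[\pi^*\omega_Y],
\end{equation}
where $\omega_Y$ is the restriction of an ambient K\"ahler form. Let $U\subset Y$ be a nonempty connected open set of smooth points over which $\pi$ is a holomorphic fiber bundle. By (\ref{class}) its fiber $F$ is a Fano manifold, of dimension $r=n-m$. For $x\in\pi^{-1}(U)$, the restriction of $\omega(t)$ to the orthogonal complement of the fiber defines a Hermitian form $H=H(x,t)$ on $T_{\pi(x)}Y$.

\begin{theorem}\label{thm2}
In this setting, for any fiber $F$ and any $\ve>0$, the following hold.
\begin{enumerate}
\item[(a)] There is a smooth K\"ahler metric $\omega_T$ on $U$ such that $\omega(t)\to\pi^*\omega_T$ as currents on $\pi^{-1}(U)$.
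\item[(b)] Over compact subsets of $U$, $|H-\omega_T|\le C_\ve(T-t)^{1-\ve}$.
\item[(c)] If $U=Y$, the distance functions of $\omega(t)$ and $\omega_T$ satisfy
$$|d_t(x,x')-d_T(\pi(x),\pi(x'))|\le C_\ve(T-t)^{1/2-\ve}\quad\text{for all }x,x'\in X.$$
Thus $(X,\omega(t))$ converges to $(Y,\omega_T)$ in the Gromov-Hausdorff sense.
\end{enumerate}
\end{theorem}

Whether the convergence is smooth on the total space depends only on the fiber.

\begin{theorem}\label{thm3}
In the same setting, as $t\to T$:
\begin{enumerate}
\item[(a)] $\omega(t)\to\pi^*\omega_T$ in $C^\infty_{\rm loc}(\pi^{-1}(U))$ if and only if $F$ is K-semistable. In that case the difference is $O((T-t)^{1-\ve})$ in $C^\ell_{\rm loc}$ for all $\ell$ and all $\ve>0$.
\item[(b)] $(\omega(t)-\pi^*\omega_T)/(T-t)$ converges in $C^\infty_{\rm loc}(\pi^{-1}(U))$ if and only if $F$ admits a K\"ahler-Einstein metric. In that case the limit restricts to a K\"ahler-Einstein metric on each fiber.
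\end{enumerate}
\end{theorem}

We make some remarks on these results. Part (b) of Theorem \ref{thm3} applies to every projective bundle, and so to all the collapsing cases of \cite[Theorem 1.3]{SW1}. It also applies to every collapsing K\"ahler surface away from its singular fibers. Theorem \ref{thm2} needs no bound on the full curvature, and such a bound of Type I fails for general $F$ \cite{JS2}. One may take $\ve=0$ in Theorem \ref{thm2}(c) by using the fiber diameter bound of \cite{JS4}. For collapsing in infinite time, smooth convergence is due to Hein, Lee and Tosatti \cite{HLT}. Our proof uses local triviality in an essential way, and we do not settle the case of fibers with varying complex structure.

The main tool is an estimate of Calder\'on-Zygmund type along the flow (Proposition \ref{CZ}). It bounds $\ddb u$ by $(\partial_t-\Delta)u$, with a loss smaller than any power of the regularity scale. We apply it to the derivatives of a local potential in the base directions. The fact that the first of these derivatives solve the heat equation was used in \cite{JS2} for the $C^{1,1}$ bound. The combination of the Hodge heat flow with entropy and hypercontractivity, on which our estimate rests, also appears in \cite{JS3}. Polynomial bounds like those of Section \ref{rough} are derived in \cite{JS4} from the Type I scalar curvature estimate. We give a direct proof, and the theorems above do not depend on \cite{JS1,JS2,JS3,JS4}.

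Section \ref{background} collects background material. In Section \ref{rough} we show that the flow degenerates at most polynomially, and in Section \ref{heat} we prove the linear estimate. Parts (a) and (b) of Theorem \ref{thm2} are proved in Section \ref{base}, and Theorem \ref{thm3} in Section \ref{stability}. Section \ref{GH} treats Gromov-Hausdorff convergence and completes the proofs of Theorems \ref{thm1} and \ref{thm2}.

\section{Background}\label{background}

We rescale so that $T=1$, and write $\tau=1-t$ and $s=-\log\tau$. The Riemannian metric associated to $\omega$ is $g=2\omega(\cdot,J\cdot)$. Then $\partial_tg=-2\Ric(g)$, and the Laplacian of $g$ is $\Delta=\tr_\omega\ddb$. We put $\Box=\partial_t-\Delta$ and denote the scalar curvature by $R$.

\subsection{The Monge-Amp\`ere equation}

Let $\chi=\pi^*\omega_Y$, and choose a volume form $\Omega$ with $\ddb\log\Omega=\chi-\omega_0$. Then $\omega=\tau\omega_0+t\chi+\ddb\varphi$, where
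$$\dot\varphi=\log\frac{\omega^n}{\tau^r\Omega},\qquad\varphi(0)=0 .$$
With $v=\tau\dot\varphi+\varphi$, differentiation gives
\begin{equation}\label{ids}
\ddot\varphi=\frac r\tau-R,\quad \Box\dot\varphi=\tr_\omega(\chi-\omega_0)+\frac r\tau,\quad \dot v=r-\tau R,\quad\Box v=\tr_\omega\chi-m .
\end{equation}
The parabolic Schwarz lemma \cite{Y,ST} states that
\begin{equation}\label{schwarz}
\Box\log\tr_\omega\chi\le C_0\tr_\omega\chi,\qquad\Box\log\tr_\omega\omega_0\le C_0\tr_\omega\omega_0 .
\end{equation}
The following bounds are standard (cf. \cite{SSW,FZ}).

\begin{lemma}\label{basic}
We have $\ddot\varphi\le C/\tau$, $\dot\varphi\le C+rs$, $|\varphi|\le C$ and $\omega\ge C^{-1}\chi$.
\end{lemma}

\begin{proof}
Since $R\ge-C$, (\ref{ids}) gives the first two bounds, and hence $\varphi\le C$. It also gives $v\le C$. From $\Box v\ge-m$ we get $v\ge-C$, so $\varphi=v-\tau\dot\varphi\ge-C$. For the last bound apply the maximum principle to $\log\tr_\omega\chi-(C_0+1)v$.
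\end{proof}

In particular, a fixed function $\zeta\in C_c^\infty(U)$, regarded as a function on $X$, satisfies
\begin{equation}\label{cutoff}
|\nabla\zeta|+|\Delta\zeta|\le C .
\end{equation}

\subsection{Product coordinates}

Fix a coordinate ball $B\subset U$ with $\pi^{-1}(B)=B\times F$. Let $y$ be the coordinate on $B$, with Euclidean metric $\omega_B$. Fix a volume form $\Omega_F$ on $F$ such that $\omega_F=-\ddb\log\Omega_F$ is K\"ahler. Write $\omega_Y=\ddb\phi_Y$ and $\Omega=e^{-q}\,\omega_B^m\wedge\Omega_F$. The function $\phi=\phi_Y+\tau q+\varphi$ then satisfies
\begin{equation}\label{local}
\omega=\tau\omega_F+\ddb\phi,\qquad\dot\phi=\log\frac{\omega^n}{\tau^r\,\omega_B^m\wedge\Omega_F}.
\end{equation}
This equation is invariant under translations in $y$. Put
$$\theta=\tau^{-1}\omega|_{\{y\}\times F},\qquad W(y,t)=\tau^{-1}\osc_F\phi(y,\cdot,t).$$
Splitting the tangent space orthogonally, we have
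\begin{equation}\label{split}
\dot\phi=\log\frac{\theta^r}{\Omega_F}+\log\frac{\binom nmH^m}{\omega_B^m},\qquad H\ge C^{-1}\omega_Y .
\end{equation}

Estimates on $B\times F$ are always meant on $K\times F\times[0,1)$, for each compact $K\subset B$, with constants depending on $K$. The symbol $O(\tau^{a-})$ means $O(\tau^{a-\ve})$ for every $\ve>0$. A function is \emph{tame} if each of its partial derivatives in space and time, of any order including zero, is bounded over each $K$ by some power of $\tau^{-1}$.

\subsection{The conjugate heat kernel}

Fix $x_0\in X$ and $t_0\in[1/2,1)$. For $t<t_0$ put $\sigma=t_0-t$, and let $d\nu=(4\pi\sigma)^{-n}e^{-f}dV_{g(t)}$ be the conjugate heat kernel based at $(x_0,t_0)$. This is a probability measure which tends to the point mass at $x_0$ as $\sigma\to0$, and
\begin{equation}\label{dual}
\frac d{dt}\int u\,d\nu=\int\Box u\,d\nu
\end{equation}
for every smooth $u$. We write $\|\cdot\|_p$ for the $L^p(\nu)$ norm, and $\|\cdot\|$, $\langle\cdot,\cdot\rangle$ for the $L^2(\nu)$ norm and inner product. Let $S=\Ric+\nabla^2f-g/2\sigma$. With $C$ independent of $(x_0,t_0)$,
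\begin{equation}\label{entropy}
\int_0^{t_0}\sigma\|S\|^2\,d\sigma\le C,\qquad\|\nabla f\|^2\le\frac C\sigma .
\end{equation}
The first bound is Perelman's entropy formula \cite{P}, together with the lower bound for the entropy of $g(0)$. The second follows from $\int\sigma(|\nabla f|^2+R)\,d\nu\le n$ \cite[Section 5]{Ba} and $R\ge-C$.

We also use hypercontractivity \cite[Theorem 12.1]{Ba}, which comes from the logarithmic Sobolev inequality of Hein and Naber \cite{HN}. If $u\ge0$ and $\Box u\le0$, then
\begin{equation}\label{hyper}
\|u\|_2\text{ at time }t_0-\sigma/3\quad\text{is at most}\quad\|u\|_{4/3}\text{ at time }t_0-\sigma .
\end{equation}

\subsection{Potentials on a Fano manifold}

Let $\cH$ be the space of $\psi\in C^\infty(F)$ with $\theta_\psi=\omega_F+\ddb\psi>0$. Define
$$\MA(\psi)=\frac{\theta_\psi^r}{\int\omega_F^r},\qquad\mu(\psi)=\frac{e^{-\psi}\Omega_F}{\int e^{-\psi}\Omega_F},\qquad h=\log\frac{\MA(\psi)}{\mu(\psi)},$$
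and
$$I(\psi)=\int\psi\,(\MA(0)-\MA(\psi)),\qquad\cP(\psi)=\int h\,(\MA-\mu).$$
The metric $\theta_\psi$ is K\"ahler-Einstein exactly when $h=0$. The quantity $\cP$ is the sum of the two relative entropies of $\MA$ and $\mu$. Pinsker's inequality and the bound $h(1-e^{-h})\ge c\min(h^2,|h|)$ give
\begin{equation}\label{pinsker}
\Big(\int|\MA-\mu|\Big)^2\le\cP,\qquad\Big|\int h\,\mu\Big|\le\cP,\qquad\int|h|\MA\le C(\cP+\sqrt\cP).
\end{equation}
The Ding functional $\cD$ is defined by $\cD(0)=0$ and $d\cD=\mu-\MA$. It is unchanged by adding constants, and $|\cD(\psi)-\cD(\psi')|\le\osc(\psi-\psi')$. An automorphism $\lambda$ of $F$ acts on $\cH$ by $e^{-\lambda\cdot\psi}\Omega_F=\lambda^*(e^{-\psi}\Omega_F)$. This action preserves $\cP$ and the normalized flow
\begin{equation}\label{fano}
\partial_s\psi=\psi+\log(\theta_\psi^r/\Omega_F),
\end{equation}
whose solutions exist for all $s\ge0$ \cite{Cao}. We will use the following known results.

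\begin{enumerate}
\item[(F1)] There is $\alpha>0$ such that $\int e^{-\alpha\psi}\Omega_F\le C$ whenever $\psi\in\cH$ and $\sup\psi=0$ \cite{T}. For such $\psi$ and every $p>0$, $\log\int e^{-p\psi}\Omega_F\le C_p(1+I(\psi))$ \cite{BB}.
\item[(F2)] For a smooth path in $\cH$, $I(\psi(s))\le C\big(\sup|\psi(0)|+\int_0^s\int_F|\partial_s\psi|\MA(\psi)\,ds\big)$. This follows from the comparison of $I$ with the $L^1$ path distance in \cite{Da}.
\item[(F3)] If $F$ is K-semistable, then $\cD$ is bounded below \cite{Li}. If it is not, then $\int|\MA-\mu|$ has a positive lower bound on $\cH$ \cite[Section 4]{Be}.
\item[(F4)] If $F$ is K\"ahler-Einstein, then $\cD$ is invariant under ${\rm Aut}_0(F)$ and is minimized by the K\"ahler-Einstein potentials. Moreover $\cD(\psi)\ge C^{-1}\inf_{\lambda\in{\rm Aut}_0(F)}I(\lambda\cdot\psi)-C$ \cite{DR}.
\item[(F5)] For each $A$, the solutions of (\ref{fano}) with $\sup\psi(0)=0$ and $I(\psi(0))\le A$ lie, for $s\in[1,2]$, in a subset of $\cH$ which is compact in the $C^\infty$ topology. This is the smoothing property of \cite{GZ,DL}, for initial data in an $L^1$-compact set of potentials with zero Lelong numbers.
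\end{enumerate}

\section{Estimates for the K\"ahler-Ricci flow}\label{rough}

In this section we show that $\phi$ is tame. We begin with a form of Ko\l odziej's estimate which is logarithmic in the density.

\begin{lemma}\label{kol}
Let $\psi\in\cH$ with $\sup\psi=0$. Suppose $\theta_\psi^r\le e^A\Omega_F$ and $\int e^{-p\psi}\Omega_F\le e^L$, where $A,L,p>0$. Then $\osc\psi\le(2A+L)/p+C$, where $C$ depends only on $(F,\Omega_F)$.
\end{lemma}

\begin{proof}
Put $G=\theta_\psi^r/\Omega_F$ and $a=(2A+L)/p$. Then $\int_{\{\psi<-a\}}G^2\Omega_F\le e^{2A-pa+L}=1$. Choose a smooth $\xi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,-a-1]$ and to $0$ on $[-a,\infty)$. Let $G'=\xi(\psi)G+c$, where the constant $c>0$ makes the total masses of $G'$ and $G$ equal. Then $\|G'\|_{L^2}\le C$. By the theorems of Yau \cite{Y} and Ko\l odziej \cite{Ko}, there is $\psi'\in\cH$ with $\theta_{\psi'}^r=G'\Omega_F$ and $|\psi'|\le C$.

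At a minimum point of $\psi-\psi'$ we have $G\ge G'$. Hence $\xi(\psi)<1$ and $\psi>-a-1$ at that point. It follows that $\psi\ge-a-1-2C$ everywhere.
\end{proof}

\begin{lemma}\label{phidot}
We have $W\le C(1+s)$. The limit $\phi_T=\lim_{t\to1}\phi$ exists and depends only on $y$, and
\begin{equation}\label{onesided}
\phi-\phi_T\le\tau(W+C),\qquad\dot\phi\ge-W-C .
\end{equation}
In particular $|\dot\phi|\le C(1+s)$.
\end{lemma}

\begin{proof}
By (\ref{split}) and Lemma \ref{basic},
\begin{equation}\label{fibervol}
\theta^r\le Ce^{rs}\Omega_F .
\end{equation}
Lemma \ref{kol} with $p=\alpha$ gives $W\le C(1+s)$. The function $\phi$ is bounded and $\dot\phi$ has an integrable upper bound, so $\phi_T$ exists. It is constant on fibers because $\tau W\to0$.

At a minimum point of $\phi(y,\cdot,t)$ we have $\theta\ge\omega_F$, and so $\dot\phi\ge-C$ by (\ref{split}). Thus $\min_F\phi+Ct$ is nondecreasing in $t$. Hence $\min_F\phi\le\phi_T+C\tau$, which gives the first inequality in (\ref{onesided}). Since $\ddot\phi\le C/\tau$, Taylor's formula on $[t,1)$ gives $\phi_T\le\phi+\tau\dot\phi+C\tau$. The second inequality follows.
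\end{proof}

The next lemma will be used first with $\kappa$ large and later with $\kappa$ small.

\begin{lemma}\label{metric}
There are constants $N_\ell$, $\ell\ge0$, with the following property. Suppose that $|\dot\phi|\le\kappa s+C$ over a neighborhood of a compact set $K\subset B$, for some $\kappa>0$. Then over $K$, with $\tilde\omega=\omega_B+\tau\omega_F$,
\begin{equation}\label{equiv}
C^{-1}\tau^{N_0\kappa}\tilde\omega\le\omega\le C\tau^{-N_0\kappa}\tilde\omega,\qquad\|\theta\|_{C^\ell(F)}\le C_\ell\tau^{-N_\ell\kappa}.
\end{equation}
Moreover, each spatial derivative of the coefficients of $\omega$ is bounded over $K$ by a power of $\tau^{-1}$.
\end{lemma}

\begin{proof}
Let $A=C_0+1$ and $Q=\log(\tau\tr_\omega\omega_0)+A\dot\varphi$. By (\ref{ids}), (\ref{schwarz}) and Lemma \ref{basic},
\begin{equation}\label{Q}
\Box Q\le-\tr_\omega\omega_0+C/\tau .
\end{equation}
Thus $\tau\tr_\omega\omega_0\le C$ at a maximum point of $Q$ on $X\times[0,t]$. It follows that $Q\le C+Ars$ on $X$.

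Choose a cutoff function $\zeta$ on $B$, equal to $1$ near $K$ and supported where the hypothesis holds. By (\ref{cutoff}), $\Box\log(\tau+\zeta^2)\le C/\tau$. Hence $Q'=Q+Ar\log(\tau+\zeta^2)$ satisfies an inequality of the form (\ref{Q}). Where $\zeta=0$ we have $Q'\le C$. If the maximum of $Q'$ on $X\times[0,t]$ is attained where $\zeta\ne0$, then $\tau\tr_\omega\omega_0\le C$ there, so $Q'\le C+A\kappa s$.

Therefore $\tau\tr_\omega\omega_0\le C\tau^{-2A\kappa}$ near $K$. Together with $\omega\ge C^{-1}\chi$, this gives $\omega\ge C^{-1}\tau^{2A\kappa}\tilde\omega$. The upper bound follows from this and $\omega^n\le C\tau^{-\kappa}\tilde\omega^n$.

We now use the interior estimates of Sherman and Weinkove \cite{ShW}. Suppose a K\"ahler-Ricci flow on the unit ball of $\mathbb C^n$, for times in $[-1,0]$, lies between $N^{-1}$ and $N$ times the Euclidean metric. Then at time $0$, on the ball of half the radius, its derivatives of order $\ell$ are bounded by $C_\ell N^{\alpha_\ell}$.

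For $t_1$ near $1$ and $y_1\in K$, put $\tau_1=1-t_1$. Apply these estimates to $\tau_1^{-1}\omega(t_1+\tau_1t')$, $t'\in[-1,0]$, using the coordinate $(y-y_1)/\sqrt{\tau_1}$ on the base and fixed charts on $F$. We may take $N=C\tau_1^{-N_0\kappa}$, and the remaining claims follow.
\end{proof}

By Lemmas \ref{phidot} and \ref{metric}, the spatial derivatives of the coefficients of $\omega$ and of its inverse are polynomially bounded. By (\ref{local}) the same is true of $\dot\phi$, and hence of $\phi$ after integrating in time. Time derivatives can be converted into spatial ones using (\ref{local}). We conclude:

\begin{proposition}\label{tame}
The function $\phi$ and the coefficients of $\omega$ and of its inverse are tame.
\end{proposition}

\section{Estimates for the heat equation}\label{heat}

The first two results of this section hold for any K\"ahler-Ricci flow on a compact manifold with $t\in[0,1)$. For $0<\rho\le1/2$, we denote by $\Lambda$ any quantity of the form
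$$\Lambda=C\exp\big(C\sqrt{\log(1/\rho)}\big),$$
where $C$ depends only on the flow and may change from line to line.

\subsection{Co-closed one-forms}

On real one-forms put $D_t=\partial_t+\Ric$, and let $\Delta$ be the rough Laplacian. The operator $D_t$ is compatible with the evolving metric. The Bochner formula gives $(D_t-\Delta)du=d\Box u$. Since $J$ is parallel and commutes with $\Ric$, we also have
\begin{equation}\label{commute}
(D_t-\Delta)d^cu=d^c\Box u,\qquad d^c=\tfrac{\sqrt{-1}}2(\overline\partial-\partial).
\end{equation}

Fix $(x_0,t_0)$ as in Section \ref{background}, and put $t_1=t_0-\rho^2$. Given a one-form $\gamma$ at time $t_1$, extend it to $[0,t_1]$ by solving the backward parabolic equation
$$D_t\gamma=-\Delta\gamma+2\nabla_{\nabla f}\gamma .$$
By (\ref{dual}) and integration by parts, for every family $\beta$ of one-forms,
\begin{equation}\label{adjoint}
\frac d{dt}\langle\beta,\gamma\rangle=\langle(D_t-\Delta)\beta,\gamma\rangle,\qquad\frac d{dt}\|\gamma\|^2=2\|\nabla\gamma\|^2 .
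\end{equation}
We call $\gamma$ \emph{co-closed} if it is orthogonal in $L^2(\nu)$ to all exact forms. Equivalently, $\nabla^i\gamma_i-\gamma(\nabla f)=0$.

\begin{lemma}\label{decay}
If $\gamma(t_1)$ is co-closed, then $\|\gamma(t)\|\le\Lambda\rho\,\sigma^{-1/2}\|\gamma(t_1)\|$ for $0\le t\le t_1$.
\end{lemma}

\begin{proof}
Assume $\|\gamma(t_1)\|=1$. Take $\beta=du$ in (\ref{adjoint}), where $u$ solves the heat equation with arbitrary data at time $t$. This shows that $\gamma(t)$ is co-closed for all $t$. Integrating by parts and commuting derivatives, we obtain
$$\int\nabla_i\gamma_j\nabla^j\gamma^i\,d\nu=-\int(\Ric+\nabla^2f)(\gamma,\gamma)\,d\nu .$$
The integrand on the left is at least $-|\nabla\gamma|^2$. Hence
\begin{equation}\label{yano}
\|\nabla\gamma\|^2\ge\frac1{2\sigma}\|\gamma\|^2-\|S\|\,\|\gamma\|_4^2 .
\end{equation}

Next let $\sigma\ge3\rho^2$. Let $\beta$ solve $D_t\beta=\Delta\beta$ with arbitrary data at time $t_0-\sigma$. Then $\langle\beta,\gamma\rangle$ is constant in time. By Kato's inequality, $\sqrt{|\beta|^2+\delta}$ is a subsolution of the heat equation for each $\delta>0$. So (\ref{hyper}) gives
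$$|\langle\beta,\gamma\rangle|\le\|\beta(t_0-\sigma)\|_{4/3}\,\|\gamma(t_0-\sigma/3)\| .$$
By duality, $\|\gamma(t_0-\sigma)\|_4\le\|\gamma(t_0-\sigma/3)\|$.

Put $G(\sigma)=\sigma\|\gamma(t_0-\sigma)\|^2$. By (\ref{adjoint}), $G\le3\rho^2$ for $\sigma\le3\rho^2$. For $\sigma\ge3\rho^2$, (\ref{adjoint}) and (\ref{yano}) give
$$G'(\sigma)=\|\gamma\|^2-2\sigma\|\nabla\gamma\|^2\le6\|S\|\,G(\sigma/3).$$
Gr\"onwall's inequality, applied to the running maximum of $G$, yields
$$G\le3\rho^2\exp\Big(6\int_{\rho^2}^{t_0}\|S\|\,d\sigma\Big).$$
By (\ref{entropy}) and the Cauchy-Schwarz inequality, the integral is at most $C\sqrt{\log(1/\rho)}$.
\end{proof}

\subsection{The complex Hessian}

\begin{proposition}\label{CZ}
Let $u$ be a smooth real function on $X\times[0,1)$, and let $\Xi=\ddb u$. Fix $t_*\in[1/2,1)$, and write $|\cdot|_\infty$ for the supremum over $X\times[0,t_*]$ of the norm given by $g(t)$. Then for all $0<\rho\le1/2$,
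$$|\Xi|_\infty\le\Lambda\Big(\sup_X|du(0)|+|\Box u|_\infty\Big)+C\rho\Big(|\nabla\Xi|_\infty+\big|\Box|\Xi|^2\big|_\infty^{1/2}\Big)+\sup_{X\times[0,1/2]}|\Xi| .$$
\end{proposition}

\begin{proof}
We may assume that $|\Xi|_\infty$ is attained at a point $(x_0,t_0)$ with $t_0\ge1/2$. Write $M=\sup_X|du(0)|+|\Box u|_\infty$. Let $\gamma(t_1)=d^*_\nu\Xi(t_1)$, where $d^*_\nu$ is the adjoint of $d$ in $L^2(\nu)$. This form is co-closed. Since $\Xi=dd^cu$, at time $t_1$ we have
\begin{equation}\label{test}
\|\Xi\|^2=\langle d^cu,\gamma\rangle,\qquad\rho\|\gamma\|\le C(\rho|\nabla\Xi|_\infty+|\Xi|_\infty),
\end{equation}
where the inequality uses the bound on $\|\nabla f\|$ in (\ref{entropy}).

By (\ref{commute}), (\ref{adjoint}) and an integration by parts,
$$\Big|\frac d{dt}\langle d^cu,\gamma\rangle\Big|=|\langle d^c\Box u,\gamma\rangle|\le CM\big(\|\nabla\gamma\|+\|\nabla f\|\,\|\gamma\|\big).$$
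Divide the range $\rho^2\le\sigma\le t_0$ into at most $C\log(1/\rho)$ dyadic intervals. On the one beginning at $\sigma$, (\ref{adjoint}) and the Cauchy-Schwarz inequality bound the integral of $\|\nabla\gamma\|$ by $\sqrt\sigma\,\|\gamma(t_0-\sigma)\|$. By (\ref{entropy}), the integral of $\|\nabla f\|\|\gamma\|$ is bounded by a multiple of the same quantity. By Lemma \ref{decay}, this quantity is at most $\Lambda\rho\|\gamma(t_1)\|$. The same lemma gives $|\langle d^cu,\gamma\rangle|\le\Lambda M\rho\|\gamma(t_1)\|$ at $t=0$.

We sum these bounds, absorb the logarithm into $\Lambda$, and use (\ref{test}) to get
$$\|\Xi(t_1)\|^2\le\Lambda M(\rho|\nabla\Xi|_\infty+|\Xi|_\infty).$$
On the other hand, (\ref{dual}) gives
$$|\Xi|_\infty^2=|\Xi|^2(x_0,t_0)\le\|\Xi(t_1)\|^2+\rho^2\big|\Box|\Xi|^2\big|_\infty .$$
The proposition follows from Young's inequality.
\end{proof}

To localize this estimate we need a gradient bound. If $\Box u=0$, then $|\nabla u|^2$ and $2(t-t')|\nabla u|^2+u^2$ are subsolutions of the heat equation for $t\ge t'$. By Duhamel's principle, any smooth $u$ therefore satisfies
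\begin{equation}\label{duhamel}
\sup|\nabla u(t)|\le\min\Big(\sup|\nabla u(t')|,\ \frac{\sup|u(t')|}{\sqrt{t-t'}}\Big)+\int_{t'}^t\frac{\sup|\Box u(t'')|}{\sqrt{t-t''}}\,dt''.
\end{equation}

\begin{proposition}\label{localCZ}
Let $w$ be a tame real function on $B\times F\times[0,1)$ with $\Box w=O(\tau^{0-})$. Then
$$|w|+|\nabla w|=O(1),\qquad|\ddb w|_\omega+|\dot w|=O(\tau^{0-}).$$
\end{proposition}

\begin{proof}
Over a ball $B'\Subset B$ we have $|w|+|\nabla w|\le C\tau^{-j/4}$ for some integer $j\ge1$. If $\zeta\in C^\infty_c(B')$, then $|\Box(\zeta w)|\le C\tau^{-j/4}$ on $X$ by (\ref{cutoff}). For $t''<t$,
$$(1-t'')^{-j/4}\le\tau^{-(j-1)/4}(t-t'')^{-1/4}.$$
So the maximum principle and (\ref{duhamel}) with $t'=0$ give $|\zeta w|+|\nabla(\zeta w)|\le C\tau^{-(j-1)/4}$. We have thus lowered $j$ by one, over any smaller ball. After $j$ steps we obtain the first claim.

Now $u=\zeta w$ satisfies $\Box u=O(\tau^{0-})$ on $X$. By Proposition \ref{tame}, $|\nabla\Xi|+|\Box|\Xi|^2|^{1/2}\le C\tau^{-N}$ for some $N\ge1$. Apply Proposition \ref{CZ} with $\rho=(1-t_*)^N$. Since $\Lambda\le C_\ve(1-t_*)^{-\ve}$ for every $\ve>0$, we get $|\Xi|=O(\tau^{0-})$. Finally $\dot w=\Box w+\Delta w$.
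\end{proof}

\section{Estimates in the base directions}\label{base}

In this section $D$ denotes a product of partial derivatives in the real coordinates of $B$.

\begin{proposition}\label{horizontal}
For every $D$ of positive order,
$$|\nabla D\phi|=O(1),\qquad|\ddb D\phi|_\omega+|D\dot\phi|=O(\tau^{0-}).$$
\end{proposition}

\begin{proof}
We use induction on the order of $D$. Since $\omega_F$ and $\omega_B^m\wedge\Omega_F$ have coefficients independent of $y$, we have $D\omega=\ddb D\phi$. Differentiating (\ref{local}) shows that $\Box D\phi$ is a linear combination of the terms
$$\tr\big(\omega^{-1}\ddb D_1\phi\cdots\omega^{-1}\ddb D_j\phi\big),\qquad j\ge2,\quad D_1\cdots D_j=D,$$
where each $D_i$ has positive order. If $D$ has order one, there are no such terms. Otherwise each $D_i$ has lower order than $D$, and each term is $O(\tau^{0-})$ by induction. As $D\phi$ is tame, Proposition \ref{localCZ} applies to it.
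\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}(a) and (b)]
By Proposition \ref{horizontal} and Lemma \ref{phidot}, $D\dot\phi=O(\tau^{0-})$ for every $D$, including the identity. Integrating in time, we see that $\phi_T$ is smooth on $B$ and that
\begin{equation}\label{baserate}
D(\phi-\phi_T)=O(\tau^{1-}).
\end{equation}
Hence $\omega(t)\to\pi^*\omega_T$ as currents, where $\omega_T=\ddb\phi_T$. Being a limit of $\omega(t)$, this form does not depend on the chart. Lemma \ref{basic} gives $\omega_T\ge C^{-1}\omega_Y$, which proves (a).

For (b), let $D$ have order one, and put $w=D(\phi-\phi_T)$. Then $\Box w=\Delta D\phi_T$ is bounded by Lemma \ref{basic}, and $\nabla w$ is bounded as well. So $|\Box(\zeta w)|\le C$ for a cutoff function $\zeta$. We apply (\ref{duhamel}) to $\zeta w$ with $t'=t-\tau$, and use (\ref{baserate}), to get
\begin{equation}\label{gradw}
|\nabla w|=O(\tau^{1/2-}).
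\end{equation}

Let $\xi$ be a constant $(1,0)$ vector field on $B$, regarded as a vector field on $B\times F$. Let $\xi^V$ be its $\omega$-orthogonal projection to the fiber. By (\ref{local}),
$$\iota_\xi(\omega-\pi^*\omega_T)=\sqrt{-1}\,\overline\partial\big(\xi(\phi-\phi_T)\big).$$
Evaluating this on $\overline{\xi^V}$ and using (\ref{gradw}), we find $|\xi^V|_\omega=O(\tau^{1/2-})$. By (\ref{baserate}), $|\xi|^2_\omega=|\xi|^2_{\omega_T}+O(\tau^{1-})$. Since $|\xi|_H^2=|\xi|^2_\omega-|\xi^V|_\omega^2$, we obtain $H-\omega_T=O(\tau^{1-})$.
\end{proof}

\section{Estimates under stability conditions}\label{stability}

We now prove Theorem \ref{thm3}. Define
$$\psi=\frac{\phi-\phi_T}\tau+b,\qquad b(y)=\log\frac{\binom nm\omega_T^m}{\omega_B^m}.$$
Then
\begin{equation}\label{expansion}
\frac{\omega-\pi^*\omega_T}{\tau}=\omega_F+\ddb(\psi-b).
\end{equation}
For each $y$ we regard $\psi$ as a path in $\cH$, parametrized by $s$. We have $\theta_\psi=\theta$ and $\osc\psi=W$. By (\ref{split}) and Theorem \ref{thm2}(b), this path solves (\ref{fano}) up to a small error:
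\begin{equation}\label{perturbed}
\partial_s\psi=\psi+\log\frac{\theta_\psi^r}{\Omega_F}+O(e^{-s/2})=h+c+O(e^{-s/2}),
\end{equation}
where $c=-\log\big(\int e^{-\psi}\Omega_F/\int\omega_F^r\big)$ is constant on each fiber. Consequently
\begin{equation}\label{ding}
\frac d{ds}\cD(\psi)=-\cP(\psi)+O(e^{-s/2}).
\end{equation}

We also know now that $H\le C\omega_Y$. At a maximum point of $\phi(y,\cdot,t)$ we have $\theta\le\omega_F$, so $\dot\phi\le C$ there. Arguing as in Lemma \ref{phidot} gives $\phi-\phi_T\ge-\tau(W+C)$. Together with (\ref{onesided}), this shows
\begin{equation}\label{psibound}
|\psi|\le W+C .
\end{equation}

\subsection{The case of a K-semistable fiber}

Suppose that $F$ is K-semistable. By (F3) and (\ref{ding}), $\int_0^\infty\cP\,ds\le C$. Apply (F2) to the path $\psi-\int_0^sc\,ds$. Using (\ref{perturbed}), (\ref{pinsker}) and the Cauchy-Schwarz inequality, we get
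$$I(\psi(s))\le C(1+\sqrt s).$$
By (\ref{fibervol}), (F1) and Lemma \ref{kol}, for every $p>0$,
$$W\le\frac{2rs}p+C_p(1+\sqrt s).$$
Thus $W=o(s)$, locally uniformly in $y$.

For $t\ge1/2$, Taylor's formula and $\ddot\phi\le C/\tau$ give $\tau\dot\phi(t)\le\phi(t)-\phi(t-\tau)+C\tau$. With (\ref{psibound}) and (\ref{onesided}), this yields
$$-W(t)-C\le\dot\phi(t)\le W(t)+2W(t-\tau)+C .$$
So Lemma \ref{metric} applies with every $\kappa>0$. It shows that $\|\theta\|_{C^\ell(F)}=O(\tau^{0-})$ for all $\ell$, and that
\begin{equation}\label{thetalower}
\theta\ge C_\ve^{-1}\tau^\ve\omega_F\quad\text{for all }\ve>0 .
\end{equation}

By (\ref{psibound}) and Schauder estimates on $F$, all derivatives of $\psi$ in the fiber directions are $O(\tau^{0-})$. By (\ref{baserate}), so are all derivatives in the base directions. Let $\Delta_B$ and $\Delta_F$ be the Laplacians of $\omega_B$ and $\omega_F$. The operator $\Delta_B^{2\ell}+\Delta_F^{2\ell}$ is elliptic on $B\times F$, so interior estimates control the mixed derivatives too. Hence
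\begin{equation}\label{allder}
\|\psi\|_{C^\ell(K\times F)}=O(\tau^{0-})\quad\text{for all }\ell .
\end{equation}
By (\ref{expansion}), this is the convergence claimed in Theorem \ref{thm3}(a).

Conversely, suppose only that on one fiber the form $\omega|_{\{y\}\times F}=\tau\theta$ is bounded in every $C^\ell$ norm. This form is positive and lies in $\tau[\omega_F]$, so its $L^1$ norm is $O(\tau)$. Interpolation between $L^1$ and $C^\ell$, with $\ell$ large, gives $\theta\le C_\ve\tau^{-\ve}\omega_F$ for every $\ve>0$. Lemma \ref{kol} with $p=\alpha$ then gives $W=o(s)$, so $\cD(\psi)=o(s)$. By (\ref{ding}), $\cP(\psi(s_j))\to0$ for some sequence $s_j\to\infty$. By (\ref{pinsker}) and (F3), $F$ is K-semistable. This proves Theorem \ref{thm3}(a).

\subsection{The case of a K\"ahler-Einstein fiber}

Suppose that $F$ admits a K\"ahler-Einstein metric, and put $\cD_0=\cD-\inf\cD$. Since $\cD$ is bounded below, (\ref{thetalower}) and (\ref{allder}) hold. We need the following \L ojasiewicz inequality.

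\begin{lemma}\label{loj}
On any $C^\infty$-compact subset of $\cH$, we have $\cD_0\le C\cP$.
\end{lemma}

\begin{proof}
It suffices to prove this near each $\psi_*\in\cH$. If $\cP(\psi_*)>0$, it follows from continuity. Otherwise $\theta_{\psi_*}$ is K\"ahler-Einstein and $\cD_0(\psi_*)=0$. Let $\Delta_*$ be its Laplacian.

Both $\cD_0$ and $\cP$ are invariant under ${\rm Aut}_0(F)$ and under adding constants. By Matsushima's theorem, the tangent space to the orbit of $\psi_*$ is $\mathbb R\oplus\ker(\Delta_*+1)$. By the implicit function theorem, we may therefore restrict to potentials $\psi_*+u$, with $u$ small in $C^2$ and $L^2$-orthogonal to this space. For these,
$$\|h-(\Delta_*+1)u\|_{L^2}\le C\|u\|_{C^2}\|u\|_{W^{2,2}},\qquad\|u\|_{W^{2,2}}\le C\|(\Delta_*+1)u\|_{L^2}.$$
Hence $\|u\|^2_{W^{2,2}}\le C\|h\|^2_{L^2}\le C\cP$. Integrating $d\cD=\mu-\MA$ along the segment from $\psi_*$ gives $\cD_0\le C\|u\|^2_{W^{2,2}}$.
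\end{proof}

Fix $y\in K$ and $s\ge0$. Let $\tilde\psi(a)$, $0\le a\le2$, solve (\ref{fano}) with $\tilde\psi(0)=\psi(s)$. By (\ref{perturbed}) and the maximum principle,
$$|\psi(s+2)-\tilde\psi(2)|\le Ce^{-s/2}.$$
By (\ref{ding}), $\cD(\psi(s))\le C$. So (F4) and (F5) show that for $a\in[1,2]$, up to an automorphism and a constant, $\tilde\psi(a)$ lies in a compact subset of $\cH$ independent of $y$ and $s$. Along (\ref{fano}) we have $d\cD/da=-\cP\le0$. Lemma \ref{loj} therefore gives $\cD_0(\tilde\psi(2))\le\vartheta\,\cD_0(\psi(s))$ for a uniform $\vartheta<1$. Hence
$$\cD_0(\psi(s+2))\le\vartheta\,\cD_0(\psi(s))+Ce^{-s/2}.$$
Iterating this and using (\ref{ding}), we find $\delta\in(0,1/2)$ with
\begin{equation}\label{expdecay}
\int_s^\infty\cP\,ds\le Ce^{-\delta s}.
\end{equation}

Next we bound $c$. By (\ref{perturbed}),
$$\frac{dc}{ds}=\int\partial_s\psi\,\mu=c+\int h\,\mu+O(e^{-s/2}).$$
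By (\ref{psibound}) and Lemma \ref{phidot}, $|c|\le C(1+s)$. So we may integrate $d(e^{-s}c)/ds$ from $s$ to $\infty$. With (\ref{pinsker}) and (\ref{expdecay}) this gives $|c|\le Ce^{-\delta s}$.

It now follows from (\ref{perturbed}), (\ref{pinsker}) and (\ref{expdecay}) that
$$\int_s^{s+1}\int_F|\partial_s\psi|\MA(\psi)\,ds\le Ce^{-\delta s/2}.$$
By (\ref{thetalower}), $\|\psi(s')-\psi(s)\|_{L^1(K\times F)}\le Ce^{-\delta s/3}$ for $s\le s'\le s+1$. Taking $K$ to be a closed ball and interpolating with (\ref{allder}), we obtain
$$\|\psi(s')-\psi(s)\|_{C^\ell(K\times F)}\le C_\ell e^{-\delta s/4}.$$
So $\psi$ converges smoothly, and by (\ref{expansion}) so does $(\omega-\pi^*\omega_T)/\tau$.

Finally, let $F$ be arbitrary and suppose that $\theta$ converges smoothly on some fiber. Then $\psi-\sup\psi$ converges smoothly on that fiber, to a function $\psi_\infty$ with $\theta_{\psi_\infty}\ge0$. In particular $\cD(\psi)$ is bounded, so $\cP\to0$ along a sequence by (\ref{ding}). By (\ref{pinsker}), $\MA(\psi_\infty)=\mu(\psi_\infty)>0$. Thus $\theta_{\psi_\infty}$ is a K\"ahler-Einstein metric. This identifies the limit above and also proves the converse in Theorem \ref{thm3}(b). \qed

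\section{Gromov-Hausdorff convergence}\label{GH}

We assume in this section that $U=Y$, so that the local estimates hold globally.

\begin{lemma}\label{diam}
The fibers have diameter $O(\tau^{1/2-})$ in $(X,d_t)$. If $F$ is K\"ahler-Einstein, they have diameter $O(\tau^{1/2})$.
\end{lemma}

\begin{proof}
The second claim is immediate from Theorem \ref{thm3}(b). For the first, note that $v$ is tame and that $\Box v$ is bounded. By Proposition \ref{localCZ} and (\ref{ids}), $\tau R=r-\dot v=O(\tau^{0-})$.

Fix $\ve>0$, and let $\rho^2=c_\ve\tau^{1+\ve}$ with $c_\ve$ so small that $|R|\le\rho^{-2}$ and $\rho\le1$. By Perelman's noncollapsing theorem in its scalar curvature form \cite{P,SeT}, every ball of radius $\rho$ in $(X,d_t)$ has volume at least $C^{-1}\rho^{2n}$.

By Lemma \ref{basic}, any such ball centered on $\pi^{-1}(y)$ lies over the $\omega_Y$-ball of radius $C\rho$ about $y$. The region over this ball has volume at most $C\tau^r\rho^{2m}$, because $H\le C\omega_Y$ and the fibers have volume $C\tau^r$. So a maximal disjoint family of $\rho$-balls centered on $\pi^{-1}(y)$ has at most $C(\tau/\rho^2)^r=C_\ve\tau^{-r\ve}$ members. The concentric balls of radius $2\rho$ cover the fiber, which is connected. Its diameter is therefore at most $C_\ve\rho\,\tau^{-r\ve}$.
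\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}(c)]
Let $x,x'\in X$. Projecting a minimizing geodesic from $x$ to $x'$ and using Theorem \ref{thm2}(b), we get
$$d_T(\pi(x),\pi(x'))\le(1+O(\tau^{1-}))\,d_t(x,x').$$
In the other direction, take a minimizing geodesic from $\pi(x)$ to $\pi(x')$, and lift it to a path starting at $x$ and orthogonal to the fibers. The lift ends on the fiber through $x'$, so
$$d_t(x,x')\le(1+O(\tau^{1-}))\,d_T(\pi(x),\pi(x'))+\sup_{y\in Y}\operatorname{diam}_{d_t}\pi^{-1}(y).$$
The estimate follows from Lemma \ref{diam}, and it holds with $\ve=0$ if $F$ is K\"ahler-Einstein. Since $\pi$ is surjective, the same bound holds for the Gromov-Hausdorff distance.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By the computation of the K\"ahler classes in \cite{SW1}, the class at time $T=(b_0-a_0)/2k$ is $2\pi(a_0+(k-2)T)$ times the class of a fiber. The hypothesis says that this coefficient is positive. Hence (\ref{class}) holds with $U=Y=\mathbb P^1$ and $F=\mathbb P^1$. The theorem follows from Theorem \ref{thm3}(b) and the preceding proof.
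\end{proof}

\end{document}
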